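# DIVISOR FUNCTIONS AND BINARY CUBIC FORMS

Claude

*Autonomous unpublished manuscript*

**Introduction**

Throughout this paper $F\in\mathbb Z[x,y]$ is an irreducible binary cubic form, $\mathcal R\subset\mathbb R^2$ is a bounded convex set with non-empty interior, and $k\ge 2$ is an integer. Let $d_k(n)$ be the number of ordered factorizations of $|n|$ into $k$ positive integers. We study the sum
$$T_k(X)=\sum_{0\ne(x,y)\in\mathbb Z^2\cap X\mathcal R}d_k(F(x,y)).$$

We put $e(t)=e^{2\pi it}$. For a real vector, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the nearest integer vector. Implied constants may depend on $F,\mathcal R,k$ and on the small exponents $\varepsilon,\eta,\delta$. The first of these is always arbitrary.

Greaves [4] found an asymptotic formula for $T_2(X)$ with a power saving. Daniel [3] improved the error term and treated quartic forms, and Leung and Pandey [12] obtained a power saving for $d_2(x^4+y^4)$. For cubic forms which split over $\mathbb Q$, see Browning [1]. The lattice point method of [3], [4] controls divisors of $F(x,y)$ up to $X^{2-\varepsilon}$, and this is just too little for $k=3$.

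In their work on prime values of $F$, Heath-Brown [6] and Heath-Brown and Moroz [7] estimated bilinear sums with one factor between $X^{1+\varepsilon}$ and $X^{3/2-\varepsilon}$. Helfgott [8] and Lachand [11] applied this to bounded multiplicative functions, with logarithmic savings. These methods miss products of two factors of size $X^{3/2}$ and products of three factors of size $X$. Such products contribute to $T_k(X)$ at the order $X^2$, and to our knowledge no formula with a power saving was known for any $k\geq3$.

We prove in Theorem (4.5) that for every $k$
$$T_k(X)=X^2P(\log X)+O(X^{2-\delta_k}),$$
where $\delta_k>0$ and $P$ is a polynomial of degree $k-1$.

In §1 we collect two elementary lemmas. In §2 we prove a bilinear estimate which includes the case of equal factors. In §3 we estimate the minor arcs for the equation $\mathrm{Tr}(\omega a_1\cdots a_k)=0$ in a cubic field, including the case of three equal factors. The theorem is deduced in §4, and §5 contains some comments on it.

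## §1. Orthogonal pairs of integer vectors

For $0\ne a\in\mathbb Z^3$ let $\mathrm{cont}(a)$ be the greatest common divisor of the coordinates, and put $a^0=a/\mathrm{cont}(a)$. We often use the following fact. If a symmetric convex plane region contains two independent points of a lattice, then the number of lattice points in it is $O(\text{area}/\text{covolume})$.

**Lemma (1.1)** *Let $A,B,E\ge1$ and $V>0$.*

(1) *There are $O((AB)^{2+\varepsilon}/E)$ pairs of non-zero $a,b\in\mathbb Z^3$ with $|a|\le A$, $|b|\le B$, $a\cdot b=0$ and $\mathrm{cont}(a)\ge E$.*

(2) *There are $O((AB)^\varepsilon VA^2B/E)$ pairs $a,a'\in\mathbb Z^3$ with*
$$|a|,|a'|\le A,\quad \mathrm{cont}(a)\ge E,\quad 0<|a\times a'|\le V,\quad |(a\times a')^0|\le B.$$

*Proof.* We begin with (1) for $E=1$. If $a_ib_i\neq0$ for some $i$, the other four coordinates determine $a_ib_i$, and we apply the divisor bound. Otherwise both $a$ and $b$ have a zero coordinate, which leaves $O(A^2B^2)$ pairs. For general $E$ we sum $(AB/f)^{2+\varepsilon}$ over $f=\mathrm{cont}(a)\ge E$.

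For (2) we fix $a$ and $b=(a\times a')^0$, and put $f=\mathrm{cont}(a)$. Then $a\times a'=jb$ with $f\mid j$ and $0<j\le V/|b|$. Each $j$ determines $a'$ modulo $\mathbb Za^0$, leaving $O(fA/|a|)$ choices. So there are $O(VA/(|a||b|))$ choices of $a'$ in all. Since $a\cdot b=0$, we can sum over dyadic ranges of $|a|,|b|$ by (1).

Q.E.D.

The next lemma is a version of a lemma of Vinogradov.

**Lemma (1.2)** *Let $\theta\in\mathbb R^3$, $Y\ge1$, $M\ge4Y$ and $0<\sigma<1/(64Y^2)$. Suppose that $\|m\theta\|\le\sigma$ for more than $2M/Y$ integers $1\le m\le M$. Then $\|q\theta\|\le4Y^2\sigma/M$ for some integer $1\le q\le Y$.*

*Proof.* Two of these integers differ by some $1\le q\le Y$. So $q\theta\equiv\zeta$ modulo $\mathbb Z^3$ with $|\zeta|\le2\sigma$, and we may assume $\zeta\ne0$. Put $L=\min(M,1/(8|\zeta|))$, so that $L\ge4Y$.

Some interval of length $L$ contains at least $L/Y$ of the integers. Two of them differ by $l$ with $L/(2Y)\le l\le L$, and $l\theta\equiv\zeta'$ with $|\zeta'|\le2\sigma$. The vectors $l\zeta$ and $q\zeta'$ are congruent and have norm at most $1/8$, so they are equal. Hence $L|\zeta|\le4Y^2\sigma<1/8$. This forces $L=M$, and the lemma follows.

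Q.E.D.

## §2. The bilinear estimate

For a finitely supported function $\alpha$ on $\mathbb Z^3$ we put $\hat\alpha(\theta)=\sum_a\alpha(a)e(\theta\cdot a)$. In this section $0<\eta\le1$ is fixed and $A$ is large.

**Definition (2.1)** *The function $\alpha$ is $(A,\eta)$–uniform if it is supported on $0<|a|\le A$, $|\alpha|\le1$, and $|\hat\alpha(\theta)|\le A^{-100}$ whenever $\|q\theta\|\le A^{\eta-1}$ for some integer $1\le q\le A^\eta$.*

We have to estimate
$$J(\alpha,B)=\sum_{0<|b|\le B}\Big|\sum_{a\cdot b=0}\alpha(a)\Big|.$$
We first assume that $B$ is appreciably larger than $A$. The strategy, which is to use Cauchy's inequality, recover $b$ from $a\times a'$ and apply a large sieve, is that of Heath-Brown [6].

**Proposition (2.2)** *If $\alpha$ is $(A,\eta)$–uniform and $A^{1+\eta}\le B\le A^{2-\eta}$, then $J(\alpha,B)\ll (AB)^2A^{-\eta/200}$.*

*Proof.* Put $E=A^{\eta/50}$. The inner sum depends only on $b^0$, and a primitive vector of size about $B_0$ has $O(B/B_0)$ multiples in our range. By Lemma (1.1)(1), the terms with $|b^0|\le B/E$ contribute $O((AB)^{2+\varepsilon}/E)$. By Cauchy's inequality it is therefore enough to show that, for $B/E\le B_0\le B$,

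(2.3) $$\sum_{b\text{ primitive}}W(b/B_0)\Big|\sum_{a\cdot b=0}\alpha(a)\Big|^2\ll A^{4+\varepsilon}B_0/E.$$

Here $W\ge0$ is a fixed smooth even function supported on $1/2\le|u|\le4$ and equal to $1$ on $1\le |u|\le 2$. Put $D=A^2/B_0$, so that $A^\eta\le D\le A^{1-\eta}E$.

We expand the square. By Lemma (1.1)(1), applied to dyadic ranges of $|a^0|$, the pairs with $a\times a'=0$ contribute $O(A^{2+\varepsilon}B_0^2)$, which is acceptable. For the other pairs $b=\pm(a\times a')^0$. By Möbius inversion they contribute
$$2\sum_{d,l\ge1}\mu(l)\sum_{dl\mid a\times a'}\alpha(a)\overline{\alpha(a')}\,W\Big(\frac{a\times a'}{dB_0}\Big).$$

Put $m=dl$. In a non-zero term we have $|a\times a'|\asymp dB_0$ and $|(a\times a')^0|\ll B_0/l$. Each pair $a,a'$ occurs in $O(A^\varepsilon)$ terms. So Lemma (1.1)(2) allows us to discard the terms satisfying any of
$$l>E,\qquad d<D/E,\qquad \gcd(a,m)>E,\qquad\gcd(a',m)>E.$$
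In the remaining terms $D/E\le m\le M$, for some $M\ge D$ with $M\ll DE$.

If $\gcd(a,m)=f$, the congruence $a\times a'\equiv0 \pmod m$ has $mf^2$ solutions $a'$ modulo $m$. So the remaining conditions modulo $m$ define a symmetric matrix on $(\mathbb Z/m)^3$ of operator norm at most $mE^2$.

The function $W((a\times a')/(dB_0))$ has derivatives of order $j$ which are $O_j(E^j)$ in the variables $a/A,a'/A$. We separate these variables by Fourier inversion, and may restrict the frequencies to a cube of side $2E^2$ in $\mathbb R^6$. Then by Parseval's identity modulo $m$ the remaining terms are

(2.4) $$\ll 1+E^{17}D^{-2}\sup_{|\zeta|\le E^2}\ \sum_{m\le M}\ \sum_{h\in(\mathbb Z/m)^3}\Big|\hat\alpha\Big(\frac hm+\frac\zeta A\Big)\Big|^2.$$

Because of the support of $\alpha$, the function $\hat\alpha$ is its own convolution with a kernel which is $O_j(A^3(1+A\|\theta\|)^{-j})$ for every $j$. Hence
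$$|\hat\alpha(\theta_0)|^2\ll A^3\int_{\|\theta-\theta_0\|\le E^2/A}|\hat\alpha(\theta)|^2d\theta+A^{-100},$$
the integral being taken in $\mathbb R^3/\mathbb Z^3$.

We insert this in (2.4). For each $m$ a given $\theta$ occurs for at most one $h$, and only if $\|m\theta\|\le\sigma=2E^2M/A$. Note that $\sigma\ll E^{-46}$. We apply Lemma (1.2) with $Y=E^{20}$. If $\theta$ occurs more than $2M/Y$ times, then $\|q\theta\|\le8E^{42}/A$ for some $q\le Y$, and so $|\hat\alpha(\theta)|\le A^{-100}$.

Since $\int|\hat\alpha|^2\ll A^3$, the double sum in (2.4) is $O(A^6M/Y)$. Therefore (2.4) is $O(A^4B_0/E^2)$, which proves (2.3).

Q.E.D.

When $A=B$ the above argument saves nothing. We get around this by dividing the solutions of $a\cdot b=0$ among pairs of sublattices in which the two lengths are different.

**Proposition (2.5)** *There is $c=c(\eta)>0$ such that $J(\alpha,B)\ll(AB)^2A^{-c}$ whenever $\alpha$ is $(A,\eta)$–uniform and $A\le B\le A^{2-\eta}$.*

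*Proof.* Choose a prime $p$ with $A^{\eta/4}\le p\le2A^{\eta/4}$, and put $\kappa=A^{\eta/10^6}$. For each line $\xi\subset\mathbb F_p^3$ let
$$\Lambda_\xi=\{a\in\mathbb Z^3\mid a\bmod p\in\xi\},\qquad\Lambda'_\xi=\{b\in\mathbb Z^3\mid b\cdot\xi=0\}.$$
We call $\xi$ bad if $\Lambda_\xi$ has a non-zero vector of norm less than $p^{2/3}/\kappa$, and good otherwise. Such a vector determines $\xi$, so $O(p^2/\kappa^3)$ lines are bad.

There are $O(A^3/\kappa^3)$ vectors $|a|\le A$ which lie in $p\mathbb Z^3$ or in a bad $\Lambda_\xi$. Since $B\ge A$, each non-zero one is orthogonal to $O(B^2/|a^0|)$ vectors $|b|\le B$. So their contribution to $J(\alpha,B)$ is
$$\ll\frac{A^3}{\kappa^3}\cdot\frac{\kappa B^2}A+\sum_{|a^0|<A/\kappa}\frac{AB^2}{|a^0|^2}\ll\frac{(AB)^2}\kappa.$$

Any other $a$ lies in exactly one $\Lambda_\xi$, and $a\cdot b=0$ then implies $b\in\Lambda_\xi'$. A vector $b\notin p\mathbb Z^3$ lies in $p+1$ of the $\Lambda'_\xi$. So by Lemma (1.1)(1), restoring the vectors $a\in p\mathbb Z^3$ to every good $\Lambda_\xi$ costs $O((AB)^{2+\varepsilon}/p)$. Therefore

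(2.6) $$J(\alpha,B)\ll\frac{(AB)^2}\kappa+\sum_{\xi\text{ good}}\ \sum_{\substack{b\in\Lambda'_\xi\\0<|b|\le B}}\Big|\sum_{\substack{a\in\Lambda_\xi\\a\cdot b=0}}\alpha(a)\Big|.$$

Let $\xi$ be good. Let $e_1,e_2,e_3$ be a reduced basis of $\Lambda_\xi$, with dual basis $e_j^*$. Since $\Lambda_\xi$ has index $p^2$, we have $|e_j|\ll\kappa^2p^{2/3}$ and $|e_j^*|\ll\kappa p^{-2/3}$. We use the integer coordinates $a_j=a\cdot e_j^*$ and $b_j=b\cdot e_j/p$. In these the equation is again $\sum a_jb_j=0$, and the coordinates are bounded respectively by
$$A'=C\kappa^2Ap^{-2/3},\qquad B'=C\kappa^2Bp^{-1/3}$$
for an absolute constant $C\geq 1$. With $\eta'=\eta/20$ we have $A^{1/2}\le A'\le A$ and $A'^{\,1+\eta'}\le B'\le A'^{\,2-\eta'}$.

In the new coordinates, the Fourier transform of $\alpha|_{\Lambda_\xi}$ at $\theta'$ is an average of values $\hat\alpha(\theta)$ with $\theta\in\sum\theta_j'e_j^*+p^{-1}\mathbb Z^3$. If $\|q\theta'\|\le A'^{\,\eta'-1}$, then $\|pq\theta\|\ll pA^{\eta'-1}$, because $pe_j^*\in\mathbb Z^3$. So $\alpha|_{\Lambda_\xi}$ is $(A',\eta')$–uniform.

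By Proposition (2.2), each good $\xi$ contributes $O(\kappa^8p^{-2}(AB)^2A^{-\eta/8000})$ to (2.6). There are $O(p^2)$ of them, and this proves the proposition.

Q.E.D.

## §3. The minor arcs

Let $K$ be the cubic field generated by a root of $F$, with integers $\mathcal O$, norm $\mathrm N$ and trace $\mathrm{Tr}$. For $u\in K_{\mathbb R}=K\otimes\mathbb R$ we put $|u|=\max_\sigma|\sigma u|$, where $\sigma$ runs through the embeddings of $K$.

The dual of a fractional ideal $\mathfrak a$ under the trace is denoted by $\mathfrak a^\vee$. By dual bases we identify $\mathfrak a$ and $\mathfrak a^\vee$ with $\mathbb Z^3$, so that $\mathrm{Tr}(ab)=a\cdot b$. An ideal or an integer is *fixed* if it lies in a finite set depending only on $F,k$. Let $\tau_k$ be the $k$–fold divisor function on integral ideals.

In this section $X$ is large and $X^{\delta/4}\le\Delta\le X^\delta$, where $\delta>0$ is sufficiently small in terms of $k$. We write $U\lesssim V$ if $U\ll\Delta^CV$ with $C$ depending only on $k$. A quantity is *negligible* if it is $O_j(X^{-j})$ for every $j$.

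A non-zero element has $\lesssim1$ factorizations into a bounded number of elements of size $X^{O(1)}$ in fixed ideals. This follows from the divisor bound for ideals, since only $O((\log X)^2)$ units have size $X^{O(1)}$.

A *weight of scale $A$* is a smooth function $w$ on $K_{\mathbb R}$, supported where $|\sigma u|\asymp A$ for all $\sigma$, whose derivatives of order $j\geq 0$ are $O_j(\Delta^{C(j+1)}A^{-j})$. Here again $C$ depends only on $k$.

We consider the sum

(3.1) $$S(x)=\sum_{a_1\in\mathfrak c_1,\dots,a_k\in\mathfrak c_k}\phi(a_1\cdots a_k)\,w_1(a_1)\cdots w_k(a_k)\,e(x\,\mathrm{Tr}(\omega a_1\cdots a_k)).$$

Here the $\mathfrak c_i$ are fixed ideals, $0\ne\omega\in(\mathfrak c_1\cdots\mathfrak c_k)^\vee$ and $|\omega|\lesssim1$. The function $\phi$ is bounded by $1$ and periodic modulo $q_0\mathfrak c_1\cdots\mathfrak c_k$ for a fixed integer $q_0$. Each $w_i$ is a weight of scale $A_i\ge1$, and $X\lesssim A_1\cdots A_k\lesssim X$.

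For $x\in\mathbb R/\mathbb Z$ we define
$$Q(x)=\min_{q\ge1}\max(q,X\|qx\|),$$
and we put $\mathfrak M(R)=\{x\mid Q(x)\le R\}$, $\mathfrak m(R)=\{x\mid Q(x)>R\}$. Since $\mathfrak M(R)$ has measure $O(R^2/X)$,

(3.2) $$\int_{\mathfrak m(R)}Q(x)^{-3}dx\ll\frac1{XR}.$$

**Proposition (3.3)** *There is $c=c(k)>0$ such that*
$$\int_{\mathfrak m(R)}S(x)\,dx\lesssim X^2/R\qquad\text{for }1\le R\le X^c.$$

The proof occupies the rest of this section. We start with a pointwise bound.

**Lemma (3.4)** *Let $\mathfrak a$ be a fixed ideal, $1\le A\lesssim X$, and*
$$S^*(x)=\sum_m\sum_{a\in\mathfrak a}\phi_m(a)w_m(a)e(x\,\mathrm{Tr}(ma)).$$
*Here $m$ runs through non-zero elements of $\mathfrak a^\vee$ with $|m|\lesssim X/A$, each taken $\lesssim1$ times. The $w_m$ are weights of scale $A$, uniformly in $m$, and the $\phi_m$ are bounded by $1$ and have period $q_0$. Then*
$$S^*(x)\lesssim X^3(A^{-3}+Q(x)^{-3}).$$

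*Proof.* The inner sum is $\lesssim A^3$. By Poisson summation it is negligible unless each coordinate $n$ of $q_0m$ satisfies $|n|\le M$ and $\|nx\|\le M/X$, for a suitable $M\lesssim X/A$.

Consider the points of the unimodular lattice $\{(n,nx-l)\mid n,l\in\mathbb Z\}$ in the rectangle $[-M,M]\times[-M/X,M/X]$. If they span the plane, there are $O(M^2/X)$ of them. If not, they are multiples of one vector, and at most $2M/Q(x)$ of them have $n\ne0$. As $m\ne0$, there are $O((M^2/X)^3+(M/Q(x))^3)$ relevant values of $m$.

Q.E.D.

Write $A_i=(A_1\cdots A_k)^{x_i}$ and put $\rho=10^{-3}$. The following division into cases is of the kind used in [13].

**Lemma (3.5)** *One of the following holds.*

(1) *Some $x_i$ is at least $1/3+\rho$.*

(2) *Some subsum of the $x_i$ lies in $[1/3+\rho,\,2/3-\rho]$.*

(3) *Three of the $x_i$ lie in $(1/3-2\rho,\,1/3+\rho)$, and the others have sum less than $3\rho$.*

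*Proof.* Suppose that (1) and (2) fail. Call $x_i$ small if $x_i\le1/3-2\rho$, and large otherwise. Adding a small term cannot carry a sum across the interval in (2). So there is a large term, and its sum with all the small terms is less than $1/3+\rho$. Hence the small terms have sum less than $3\rho$. Since $\sum x_i=1$, exactly three terms are large.

Q.E.D.

In case (1), Proposition (3.3) follows from Lemma (3.4) and (3.2). In case (2) we replace one factor by a model built from its local densities. A similar device was used by Browning and Heath-Brown [2].

**Lemma (3.6)** *Proposition (3.3) holds in case* (2).

*Proof.* Put $\eta=\rho/(20k)$ and $H=X^\eta$. We pass to the complementary subsum if necessary and remove very small terms. This gives a set $I$ of indices such that $x_i\ge10\eta$ for $i\in I$ and $1/3+\rho/2\le\sum_Ix_i\le1/2$.

Put $\mathfrak a=\prod_I\mathfrak c_i$, $A=\prod_IA_i$ and
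$$\alpha(a)=\sum_{\prod_Ia_i=a}\ \prod_Iw_i(a_i)\qquad(a\in\mathfrak a).$$
Normalize measures $du_i,du$ on $K_{\mathbb R}$ so that $\mathfrak c_i,\mathfrak a$ have covolume $1$. Let $V(u)du$ be the image of $\prod_Iw_i(u_i)du_i$ under multiplication. Solving $u=\prod_I u_i$ for one variable and integrating over the others, we see that $V$ is a weight of scale $A$.

For $\xi\in K/\mathfrak a^\vee$ let $\mathfrak q(\xi)\subset\mathcal O$ be its annihilator. Let $G(\xi)$ be the mean value of the periodic function $e(\mathrm{Tr}(\xi\prod_Ia_i))$. Averaging over one variable $a_{i_0}$ shows that $G(\xi)$ is the density of the tuples for which $\mathfrak q(\xi)$ divides $\prod_{i\in I\setminus\{i_0\}}a_i\mathfrak c_i^{-1}$. So $G(\xi)=G(\mathfrak q)$ depends only on $\mathfrak q=\mathfrak q(\xi)$, and $0\le G(\mathfrak q)\le\tau_k(\mathfrak q)/\mathrm N\mathfrak q$.

We define

(3.7) $$\alpha'(a)=V(a)\sum_{\mathrm N\mathfrak q(\xi)\le H^3}G(\xi)e(-\mathrm{Tr}(\xi a))=V(a)\sum_{\mathfrak d\mid a\mathfrak a^{-1}}\lambda_{\mathfrak d},$$

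where, by Möbius inversion,
$$\lambda_{\mathfrak d}=\mathrm N\mathfrak d\sum_{\mathfrak d\mid\mathfrak q,\ \mathrm N\mathfrak q\le H^3}\mu(\mathfrak q\mathfrak d^{-1})G(\mathfrak q)\lesssim1.$$
In particular both $\alpha$ and $\alpha'$ are $\lesssim1$.

Suppose $\theta=\xi+\zeta$, where $q\xi\in\mathfrak a^\vee$ for some $q\le H$ and $|\zeta|\ll H/A$. Each $A_i$ with $i\in I$ exceeds $H^9$. So Poisson summation in residue classes modulo $q$ gives
$$\hat\alpha(\theta)=G(\xi)\int V(u)e(\mathrm{Tr}(\zeta u))\,du$$
up to a negligible error. Poisson summation gives the same formula for $\hat\alpha'(\theta)$, since $\xi$ occurs in (3.7) and the other frequencies there are at distance $\gg H^{-4}$ from $\xi$. Hence

(3.8) $\qquad\hat\alpha(\theta)-\hat\alpha'(\theta)$ is negligible if $\|q\theta\|\le H/A$ for some $q\le H$.

Let $S'$ be the sum obtained from $S$ by replacing $\alpha$ by $\alpha'$. Put $b=\omega\prod_{i\notin I}a_i\in\mathfrak a^\vee$. Then $0<|b|\lesssim X/A$, and each $b$ arises $\lesssim1$ times. We remove $\phi$ by restricting $a$ to residue classes modulo $q_0$.

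If $x\in\mathfrak M(R)$, then $\|qxb\|\lesssim R/A$ for some $q\le R$. So by (3.8), $S-S'$ is negligible on $\mathfrak M(R)$ for $R\le H^{1/2}$.

By (3.8) again, the restriction of $\alpha-\alpha'$ to a residue class modulo $q_0$ is $(A^*,\eta)$–uniform for some $A^*\asymp A$, after division by a factor $\lesssim1$. We can choose a bound $B$ for the coordinates of $b$ with $A^*\le B\le (A^{*})^{2-\eta}$ and $A^*B\lesssim X$. Then Proposition (2.5) gives $\int_0^1(S-S')\,dx\lesssim X^{2-c}$ for some $c=c(k)>0$. So it is enough to estimate the integral of $S'$ over $\mathfrak m(R)$.

In the last sum of (3.7) write $\mathfrak d\mathfrak a=d\mathfrak a'$, where $\mathfrak a'$ is a fixed ideal and $|\sigma d|\asymp(\mathrm N\mathfrak d)^{1/3}\le H$ for all $\sigma$. Then $a=da'$ with $a'\in\mathfrak a'$, and $V(da')$ is a weight of scale $A/|d|$. We group the terms by $\mathfrak a'$ and by dyadic ranges of $|d|$, and apply Lemma (3.4) with $m=bd$. This gives
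$$S'(x)\lesssim X^3(H^3A^{-3}+Q(x)^{-3})\lesssim X^{2-\rho}+X^3Q(x)^{-3}.$$
The lemma now follows from (3.2).

Q.E.D.

In case (3) the bound of Lemma (3.4) only just fails. This permits us to replace the integral by an average over fractions with large prime denominators, as in Jutila's form of the circle method [10].

**Lemma (3.9)** *Proposition (3.3) holds in case* (3).

*Proof.* Let the three large terms be $x_1,x_2,x_3$. Put $P=X^{11/20}$ and let $\mathcal P$ be the set of primes in $[P,2P]$ which are inert in $K$. By the Chebotarev density theorem, $\#\mathcal P\asymp P/\log P$. Let $L=\sum_{p\in\mathcal P}(p-1)$ and
$$\nu(x)=\frac X{2L}\,\#\{(p,\lambda)\mid p\in\mathcal P,\ 0<\lambda<p,\ \|x-\lambda/p\|\le1/X\}.$$

The mean of $\nu$ is $1$. Evaluating the Ramanujan sums, we find that its $j$–th Fourier coefficient, for $j\ne0$, is
$$\ll P^{-1}\log P\,\log(2|j|)\min(1,X/|j|).$$
So $\int_0^1|1-\nu|\,dx\lesssim X^{1/2}/P=X^{-1/20}$.

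If $\nu(x)\ne0$ and $q\le X/(4P)$, then $\|qx\|\ge1/(4P)$. So $\nu$ vanishes on $\mathfrak M(X^{1/3})$. By Lemma (3.4) we have $S(x)\lesssim X^{2+6\rho}+X^3Q(x)^{-3}$, and the second term can be omitted outside $\mathfrak M(X^{1/3})$. Therefore, for $R\le X^{1/3}$,

(3.10) $$\int_{\mathfrak m(R)}S\,dx-\int_0^1S\nu\,dx\lesssim X^{2+6\rho-1/20}+X^2/R.$$

It remains to estimate $\int S\nu\,dx$. Write $x=\lambda/p+\beta$ with $|\beta|\le 1/X$. We fix $\beta$, the residue classes of $a_1,a_2,a_3$ modulo $q_0$, and the other variables. There are $\lesssim X^{9\rho}$ choices for the other variables. Put $r=\omega\prod_{i>3}a_i$.

The function $e(\beta\,\mathrm{Tr}(ra_1a_2a_3))$ has derivatives of order $j$ which are $O_j(\Delta^{Cj})$ in the variables $a_i/A_i$. By Fourier inversion we may absorb it in the weights, at a cost $\lesssim1$.

For $p\in\mathcal P$ the ring $\mathcal O/p$ is a field. The elements $r,a_1,a_2,a_3$ are non-zero in it, as they are much smaller than $p$. Let $\Gamma_p$ be the group of characters of $(\mathcal O/p)^\times/\mathbb F_p^\times$. For such a character let $\gamma(\chi)$ be its Gauss sum and $U_i(\chi)=\sum w_i(a_i)\chi(a_i)$, the sum being over the chosen residue class. For $u\in(\mathcal O/p)^\times$,
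$$\sum_{0<\lambda<p}e(\lambda\,\mathrm{Tr}(u)/p)=\frac{p-1}{p^3-1}\sum_{\chi\in\Gamma_p}\gamma(\bar\chi)\chi(u).$$
So we have to bound

(3.11) $$\frac1{\#\mathcal P}\sum_{p\in\mathcal P}p^{-3}\sum_{\chi\in\Gamma_p}|\gamma(\chi)U_1(\chi)U_2(\chi)U_3(\chi)|.$$

The trivial characters contribute $\lesssim X^3/P^3=X^{27/20}$. For the others $|\gamma(\chi)|=p^{3/2}$. Poisson summation modulo $q_0p$ gives, up to a negligible error,
$$|U_i(\chi)|=A_i^3p^{-3/2}\Big|\sum_{h\in\mathfrak c_i^\vee,\ 0<|h|\lesssim P/A_i}c_{i,p}(h)\bar\chi(h)\Big|,$$
where $c_{i,p}(h)\lesssim1$ does not depend on $\chi$. We use this for $i=2,3$. The product of the two sums over $h$ is a sum of the same kind over a fixed ideal, of length $\lesssim M_0=P^2/(A_2A_3)$.

Next we claim that if $m$ runs through a fixed ideal, $1\le M\le X$ and $c_p(m)\lesssim1$, then

(3.12) $$\frac1{\#\mathcal P}\sum_{p\in\mathcal P}\sum_{\chi\in\Gamma_p}\Big|\sum_{0<|m|\le M}c_p(m)\chi(m)\Big|^2\lesssim P^2M^3+M^6.$$

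By orthogonality, the sum over $\chi$ is $\lesssim P^2$ times the number of pairs $m,m'$ whose coordinate vectors satisfy $p\mid m\times m'$. There are $O(M^3)$ pairs with $m\times m'=0$. Each of the other pairs occurs for $O(1)$ primes and has $|(m\times m')^0|\ll M^2/P$. By Lemma (1.1)(2) there are $\lesssim M^6/P$ such pairs. This proves (3.12).

We have $A_1^3\lesssim P^2\lesssim M_0^3$. So by Cauchy's inequality and (3.12), the non-trivial characters contribute to (3.11)
$$\lesssim P^{-9/2}(A_2A_3)^3\cdot PA_1^{3/2}\cdot M_0^3=P^{5/2}A_1^{3/2}\lesssim X^{15/8+3\rho/2}.$$
After summing over the other variables we get $\int S\nu\,dx\lesssim X^{19/10}$. Together with (3.10) this proves the lemma.

Q.E.D.

This completes the proof of Proposition (3.3).

## §4. The asymptotic formula

We keep the notation of §3. Let $\vartheta\in K$ be a root of $F(x,1)$, $\mathfrak c=\mathcal O+\mathcal O\vartheta$, and $c_F$ the content of $F$. By Gauss's lemma,
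$$|F(x,y)|=c_F\,\mathrm N((x-\vartheta y)\mathfrak c^{-1}).$$
Choose $0\ne\omega_0\in\mathfrak c^\vee$ with $\mathrm{Tr}(\omega_0)=\mathrm{Tr}(\omega_0\vartheta)=0$. Let $q_0$ be the index of $\mathbb Z+\mathbb Z\vartheta$ in $\{n\in\mathfrak c\mid\mathrm{Tr}(\omega_0n)=0\}$. Let $\phi$ be the characteristic function of $\mathbb Z+\mathbb Z\vartheta+q_0\mathfrak c$. Then $n\in\mathfrak c$ belongs to $\mathbb Z+\mathbb Z\vartheta$ if and only if $\mathrm{Tr}(\omega_0n)=0$ and $\phi(n)=1$.

Define $g$ on integral ideals by $d_k(c_F\mathrm N\mathfrak n)=(g*\tau_k)(\mathfrak n)$. Then $g(\mathfrak d)\ll(\mathrm N\mathfrak d)^\varepsilon$. Both $d_k(c_F\mathrm N\mathfrak n)$ and $\tau_k(\mathfrak n)$ are products of local factors over the rational primes $p$. For $p\nmid c_F$ these factors agree on ideals of norm $1$ or $p$. So $g(\mathfrak d)=0$ if some prime $p\nmid c_F$ divides $\mathrm N\mathfrak d$ exactly once. Let $g_\Delta$ be the restriction of $g$ to $\mathrm N\mathfrak d\le c_F\Delta^7$.

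We choose a smooth function $0\le W\le1$ on $K_{\mathbb R}$, depending on $\Delta$ but not on $X$. It is supported where $1/(2\Delta)\le|\sigma u|\ll1$ for all $\sigma$, and its derivatives of order $j$ are $O_j(\Delta^j)$. Moreover $W(x-\vartheta y)$ equals the characteristic function of $\mathcal R$, except within distance $O(1/\Delta)$ of the boundary of $\mathcal R$ or of the real zeros of $F$. We put
$$S_\Delta(x)=\sum_{0\ne n\in\mathfrak c}\phi(n)\,(g_\Delta*\tau_k)(n\mathfrak c^{-1})\,W(n/X)\,e(x\,\mathrm{Tr}(\omega_0n)).$$

**Lemma (4.1)** *We have $T_k(X)=\int_0^1S_\Delta(x)\,dx+O(X^{2+\varepsilon}/\Delta)$.*

*Proof.* Both sides are sums over pairs $(x,y)$ of terms which are $O(X^\varepsilon)$. So it is enough to show that the terms differ for only $O(X^{2+\varepsilon}/\Delta)$ pairs. The smoothing affects $O(X^2/\Delta)$ pairs, and $O(X^2/\Delta)$ pairs have $t=\gcd(x,y)>\Delta$.

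Next we remove large square factors, as in Greaves [5]. The primitive pairs for which $m^2\mid F$ lie in $O(m^\varepsilon)$ lattices of index $m^2$. Each lattice contains $O(1+Y^2/m^2)$ primitive pairs of size at most $Y$. So $O(Y^{3/2+\varepsilon}+Y^{2+\varepsilon}/\Delta)$ such pairs have $m^2\mid F$ for some $m>\Delta$. Taking $Y\asymp X/t$ and summing over $t$, we may assume that $F(x,y)=t^3m^2s$ with $t,m\le\Delta$ and $s$ square-free.

Suppose $\mathfrak d$ divides $(x-\vartheta y)\mathfrak c^{-1}$ and $g(\mathfrak d)\ne0$. Then every prime dividing both $s$ and $\mathrm N\mathfrak d$ divides $c_Ftm$. So $\mathrm N\mathfrak d\le c_F\Delta^7$, and the two terms agree.

Q.E.D.

**Lemma (4.2)** *There is $C_0=C_0(k)$ such that $\int_{\mathfrak m(R)}S_\Delta(x)\,dx\ll X^2/\Delta$ for $R=\Delta^{C_0}$.*

*Proof.* By the unit theorem there is a smooth function $\psi$ on $K_{\mathbb R}^\times/\mathbb R_{>0}$ with compact support such that $\sum_{u\in\mathcal O^\times}\psi(uv)=1$ for all $v$. Let $\mathfrak c_1,\dots,\mathfrak c_k$ run through representatives of the ideal classes, and put $\mathfrak c_0=\mathfrak c(\mathfrak c_1\cdots\mathfrak c_k)^{-1}$. Then
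$$(g_\Delta*\tau_k)(n\mathfrak c^{-1})=\sum_{\mathfrak c_1,\dots,\mathfrak c_k}\ \sum_{\substack{a_0a_1\cdots a_k=n\\a_i\in\mathfrak c_i}}g_\Delta(a_0\mathfrak c_0^{-1})\,\psi(a_1)\cdots\psi(a_k).$$

Consider a non-zero term with $W(n/X)\ne0$. We have $1\ll|\mathrm Na_0|\lesssim1$, and the ratios of the conjugates of $a_0$ are $\lesssim1$. So $1\lesssim|a_0|\lesssim1$, and there are $\lesssim1$ choices for $a_0$.

We insert smooth dyadic partitions of unity in the $|\mathrm Na_i|$ for $i\ge1$. Then we separate these variables in $W(a_0\cdots a_k/X)$ by Fourier inversion. Up to a negligible error, this expresses $S_\Delta$ as a combination, of total mass $\lesssim1$, of sums (3.1) with $\omega=\omega_0a_0$.

By Proposition (3.3) the integral is $O(\Delta^{C}X^2/R)$ for $R\le X^c$, where $C$ and $c$ depend only on $k$. We take $C_0=C+1$, which is permissible as $\delta$ is small.

Q.E.D.

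On the major arcs we need only the shape of the main term.

**Lemma (4.3)** *Let $Z\ge2$ and $\mathfrak b=\mathfrak d\mathfrak c$, where $\mathfrak d$ is integral and $\mathrm N\mathfrak d\le Z$. Let $f$ be a function on $\mathfrak b/q\mathfrak b$ with $|f|\le1$, where $q\le Z$. Let $U$ be smooth, supported where $Z^{-1}\le|\sigma u|\le Z$ for all $\sigma$, with derivatives of order $j$ which are $O_j(Z^j)$. Then*
$$\sum_{0\ne n\in\mathfrak b}f(n)\tau_k(n\mathfrak b^{-1})U(n/X)=X^3P^*(\log X)+O(Z^{C}X^{3/2}),$$
*where $C=C(k)$ and $P^*$ is a polynomial of degree less than $k$ which does not depend on $X$.*

*Proof.* We fix $\mathfrak e=n\mathfrak b^{-1}+q\mathcal O$. Then $n\mathfrak b^{-1}=\mathfrak e\mathfrak n$ with $\mathfrak n$ prime to $\mathfrak f=q\mathfrak e^{-1}$. Let $\mathcal C_{\mathfrak f}$ be the idele class group of $K$ modulo the finite unit ideles congruent to $1$ modulo $\mathfrak f$.

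Summing $f(n)U(n/X)$ over the generators $n$ of $\mathfrak b\mathfrak e\mathfrak n$ gives the value of a smooth compactly supported function $\Phi$ on $\mathcal C_{\mathfrak f}$ at the class of $\mathfrak n$ translated by $X$. The function $\Phi$ does not depend on $X$. By Fourier inversion on $\mathcal C_{\mathfrak f}$, our sum becomes
$$\sum_\chi\frac1{2\pi i}\int_{\mathrm{Re}\,s=2}\hat\Phi(s,\chi)X^{3s}\sum_{\mathfrak n}\frac{\tau_k(\mathfrak e\mathfrak n)\chi(\mathfrak n)}{(\mathrm N\mathfrak n)^s}\,ds,$$
where $\chi$ runs through the Hecke characters modulo $\mathfrak f$ which are trivial on $\mathbb R_{>0}$.

The function $\hat\Phi$ is entire in $s$. On vertical strips it is $O_j(Z^{O(j+1)}(1+|s|+t_\chi)^{-j})$, where $t_\chi$ is the size of the archimedean parameters of $\chi$. The Dirichlet series is $L(s,\chi)^k$ times an entire finite Euler product, which is $O(Z^{O_k(1)})$ for $\mathrm{Re}\,s\ge1/2$.

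The function $L(s,\chi)$ is entire, apart from a simple pole at $s=1$ for the trivial character. Away from the pole it grows at most polynomially in $Z,|s|,t_\chi$ (see Chapter 5 of [9]). Moving the contour to $\mathrm{Re}\,s=1/2$ proves the lemma.

Q.E.D.

Let $R=\Delta^{C_0}$. Then $\mathfrak M(R)$ is the disjoint union of the arcs $x=\lambda/q+z/X$ with $q\le R$, $\gcd(\lambda,q)=1$ and $|z|\le R/q$. For each $\mathfrak d$ in the support of $g_\Delta$ we apply Lemma (4.3) with
$$f(n)=\phi(n)e(\lambda\,\mathrm{Tr}(\omega_0n)/q),\qquad U(u)=W(u)e(z\,\mathrm{Tr}(\omega_0u)),\qquad Z\lesssim1.$$
These functions and the ranges of $\mathfrak d,q,\lambda,z$ depend on $\Delta$ but not on $X$. Since $dx=dz/X$, there is a polynomial $P_\Delta$ of degree less than $k$, independent of $X$, such that
$$\int_{\mathfrak M(R)}S_\Delta(x)\,dx-X^2P_\Delta(\log X)\lesssim X^{1/2}.$$

We now fix $\delta$. By Lemmas (4.1) and (4.2),

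(4.4) $$T_k(X)=X^2P_\Delta(\log X)+O(X^2\Delta^{-1/2})\qquad\text{for }\Delta^{1/\delta}\le X\le\Delta^{4/\delta}.$$

**Theorem (4.5)** *For every $k\ge2$ there is $\delta_k>0$ with the following property. For any irreducible binary cubic form $F\in\mathbb Z[x,y]$ and any bounded convex set $\mathcal R\subset\mathbb R^2$ with non-empty interior, there is a polynomial $P$ of degree $k-1$, with positive leading coefficient, such that*
$$\sum_{0\ne(x,y)\in\mathbb Z^2\cap X\mathcal R}d_k(F(x,y))=X^2P(\log X)+O(X^{2-\delta_k}).$$

*Proof.* Put $\ell=(\log2)/\delta$. We compare (4.4) for $\Delta=2^j$ and $\Delta=2^{j+1}$. The polynomial $P_{2^{j+1}}-P_{2^j}$ has degree less than $k$ and is $O(2^{-j/2})$ on the interval $[(j+1)\ell,\,4j\ell]$. So its coefficient of degree $i$ is $O(2^{-j/2}j^{-i})$.

Therefore the $P_{2^j}$ converge to a polynomial $P$, and $P-P_{2^j}\ll2^{-j/2}$ on $[j\ell,4j\ell]$. Given $X$, we choose $j$ so that $\log X$ lies in this interval. Then (4.4) gives the formula with $\delta_k=\delta/8$.

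It remains to show that $T_k(X)\gg X^2(\log X)^{k-1}$. We have $d_k(n)=\sum_{d\mid n}d_{k-1}(d)$, and we keep only the square-free $d\le X^{1/2}$. Let $r(d)$ be the number of zeros of $F$ in $(\mathbb Z/d)^2$. Then
$$T_k(X)\gg X^2\sum_{d\le X^{1/2}}\mu(d)^2d_{k-1}(d)\,r(d)/d^2.$$
By the prime ideal theorem for $K$, $\sum_{p\le z}r(p)/p^2=\log\log z+O(1)$. Hence the last sum is $\gg(\log X)^{k-1}$.

Q.E.D.

## §5. Comments on the result

Over a splitting field of $K$, the equation $\mathrm{Tr}(\omega a_1\cdots a_k)=0$ becomes
$$x_1\cdots x_k+y_1\cdots y_k+z_1\cdots z_k=0.$$
So Theorem (4.5) is the non-split form of the ternary additive divisor problem. In the split case the exponential sum is a product of three sums, and Parseval's identity disposes of two of them. When $K$ is a field there is no such product, and Proposition (2.5) and Lemma (3.9) take its place.

We have not tried to optimize $\delta_k$. The polynomial $P$ was obtained as a limit, and we have not computed its coefficients.

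The proof of Lemma (3.4) depends on the longest variable having a smooth periodic coefficient. For this reason the argument does not treat the coefficients of a non-abelian Artin $L$–function in place of $d_k$. Proposition (2.5), on the other hand, requires only that $\alpha$ be uniform in the sense of Definition (2.1).
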